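\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand\bA{\mathbb A}
\newcommand\bC{\mathbb C}
\newcommand\bP{\mathbb P}
\newcommand\bQ{\mathbb Q}
\newcommand\bZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\cY{\mathcal Y}
\newcommand\Kbar{\overline K}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\inv{inv}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Stably irrational threefolds without odd cohomology}
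\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth projective rationally connected complex threefolds with $H^3(X,\bZ)=0$ which are not stably rational, and not even $\bA^1$-connected. Their integral cohomology is torsion-free and algebraic, so a cohomological decomposition of the diagonal does not imply stable rationality in dimension three. The examples are conic bundles which degenerate over a plane polygon or over a nodal curve of genus one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Conic bundles over the plane are among the simplest rationally connected varieties which can fail to be rational, and they have long served as a testing ground for obstructions to rationality. For a rationally connected complex threefold $X$, the classical cohomological obstructions come from the single group $H^3(X,\bZ)$: its torsion is the invariant of Artin--Mumford \cite{AM72}, and its free part carries the intermediate Jacobian of Clemens--Griffiths \cite{CG72}. Voisin \cite{Voi17} showed that this torsion, together with two conditions on the intermediate Jacobian, decides whether $X$ has an integral cohomological decomposition of the diagonal, which is a necessary condition for stable rationality. In this paper, we consider the case in which all of these obstructions disappear. Must a rationally connected threefold with $H^3(X,\bZ)=0$ be stably rational?

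Sarkisov \cite{Sar82} proved in 1982 that such a threefold need not be rational, using conic bundles with a discriminant curve of genus one (see also \cite{Pro18}). His method is birational rigidity, which gives no information on $X\times\bP^m$, and irrational conic bundles can be stably rational \cite{BCSS85}. Many threefolds have since been shown to be stably irrational by specialization \cite{Voi15,CTP16,HKT16,Tot16}; these arguments rule out a decomposition of the diagonal in the Chow group. Very recently, Fiammengo and L\"uders \cite{FL26} constructed stably irrational rationally connected varieties of dimensions four and seven which do have such a decomposition, and they report an independent example of Ottem. To our knowledge, no stably irrational rationally connected threefold with $H^3(X,\bZ)=0$ was known.

We answer the question above in the negative. Let $n\geq 7$ and let $a_i,b_i\in\bC$, for $i\in\bZ/n$, be algebraically independent over $\bQ$. We prove that the affine threefold
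\begin{equation}\label{e:intro}
r^2-xs^2=\prod_{i\in\bZ/n}(y-a_ix-b_i)(y-a_{i+1}x-b_i)
\end{equation}
has a smooth projective model $X$ whose integral cohomology is torsion-free, vanishes in odd degrees, and is generated by algebraic cycles (Corollary \ref{c:diagonal} and Lemma \ref{l:polygon}). Our main result (Theorem \ref{t:main}) is that $X$ is not $\bA^1$-connected, and hence is neither retract rational nor stably rational. We also obtain examples defined over $\overline\bQ$, and examples of Sarkisov's type, with an irreducible discriminant of genus one. The dimension is optimal, since rationally connected complex surfaces are rational.

The proof uses reduction modulo $2$. Differential forms on such reductions were introduced into the rationality problem by Koll\'ar \cite{Kol95} and Totaro \cite{Tot16}, and were applied to conic bundles by Ahmadinezhad--Okada \cite{AO18}. That \emph{tensor powers} of forms obstruct $R$-triviality is an observation of Colliot-Th\'el\`ene, and the idea of using it to see beyond the diagonal is taken from \cite[Section 3.1]{FL26}. As in Schreieder's method \cite{Sch19}, we avoid resolving the special fiber by making the obstruction vanish on the bad locus. The new ingredient is the degeneration. The discriminant of \eqref{e:intro} is a closed polygon with $2n$ sides, and we fold it $2$-adically onto a path with $n$ sides. The reduced conic bundle is wildly ramified along the path, and this allows pluricanonical forms on the base to have poles there (Lemma \ref{l:local}), much as multiple fibers do in Campana's theory of orbifold bases \cite{Cam04}.

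We do not prove that the diagonal of $X$ decomposes in the Chow group. This is the subject of Conjecture \ref{c:chow}; if it fails, then $X$ carries a nonzero Chow motive without cohomology.

\section{Notation}

We write $x,y,z$ for the homogeneous coordinates on $\bP^2$ and set $\Lambda=\{xz=0\}$. Varieties are complex in Sections \ref{s:bundles}, \ref{s:polygons} and \ref{s:conjectures}. In Sections \ref{s:forms} and \ref{s:main}, we let $k=\overline{\mathbb F}_2$, let $\cO=W(k)$ be its ring of Witt vectors, and let $K$ be the fraction field of $\cO$. A bar over an element denotes its reduction modulo $2$.

Let $Y$ be a projective scheme over a field and let $L$ be an extension of that field. Recall that \emph{$R$-equivalence} on $Y(L)$ is the equivalence relation generated by $\psi(0)\sim\psi(\infty)$ for all morphisms $\psi\colon\bP^1_L\to Y$. We call $Y$ \emph{universally $R$-trivial} if $Y(L)$ is a single class for every $L$. We use two standard facts.
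\begin{enumerate}[label=(R\arabic*)]
\item For smooth projective varieties over an algebraically closed field of characteristic zero, universal $R$-triviality is a birational invariant. It is equivalent to $\bA^1$-connectedness, and it holds for retract rational varieties, in particular for stably rational ones \cite{CTS77,AsM11}.
\item If $\cY$ is projective over a discrete valuation ring, then $R$-equivalent rational points of the generic fiber specialize to $R$-equivalent rational points of the special fiber. No smoothness is required; see \cite{Kol04} or \cite[Lemma 2.8]{FL26}.
\end{enumerate}

\section{Conic bundles with nodal discriminant}\label{s:bundles}

The computations in this section are of a classical kind \cite{AM72,Pro18}. We carry them out on an explicit model.

\subsection{The threefolds $X_0$ and $X$}

Let $n\geq2$, let $P,Q\in\bC[x,y,z]$ be forms of degrees $n$ and $2n-2$, and set
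\begin{equation*}
\Phi=P^2+xzQ,\qquad \Delta=\{\Phi=0\}\subset\bP^2.
\end{equation*}

\begin{definition}\label{d:admissible}
The pair $(P,Q)$ is \emph{admissible} if:
\begin{enumerate}[label=(\alph*)]
\item $P$ has exactly $2n$ distinct zeros on $\Lambda$;
\item $\Delta$ is reduced and its singularities are ordinary nodes;
\item the curve $\widetilde\Delta$ obtained by normalizing the nodes outside $\Lambda$ is connected;
\item $x/z$ is not a square in the function field of any component of $\Delta$.
\end{enumerate}
A node of $\Delta$ is a \emph{vertex} if it lies on $\Lambda$ and a \emph{crossing} otherwise. We write $\nu$ for the number of crossings.
\end{definition}

Let $\pi\colon X_0\to\bP^2$ be the flat conic bundle
\begin{equation}\label{e:X0}
v^2=xz\,t^2+2P\,tw-Q\,w^2,
\end{equation}
where the fiber coordinates $v,t,w$ have weights $n-1,n-2,0$ with respect to $x,y,z$. Multiplying by $xz$ gives $(xzt+Pw)^2-xzv^2=\Phi w^2$. Hence $X_0$ is birational to
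\begin{equation}\label{e:affine}
r^2-xs^2=\Phi(x,y,1),
\end{equation}
and its generic fiber is the conic with Brauer class $\alpha=(x/z,\Phi/z^{2n})\in\Br(\bC(\bP^2))$.

\begin{lemma}\label{l:singular}
Let $(P,Q)$ be admissible. The fiber of $\pi$ is a double line over each vertex and a pair of distinct lines over every other point of $\Delta$. The threefold $X_0$ has one ordinary double point over each crossing and is smooth elsewhere. At a vertex, both branches of $\Delta$ are transverse to $\Lambda$.
\end{lemma}

\begin{proof}
The rank of \eqref{e:X0} is at least $2$ unless $xz=P=Q=0$. Near a point of rank $2$, the equation can be written analytically as $r^2+s^2=\Phi w^2$. The total space is then smooth if $\Delta$ is smooth at the point, and has one ordinary double point if $\Delta$ has a node.

Now consider a point of $\Delta\cap\Lambda$. By (a) and symmetry, we may assume that $x=0$ and $z=1$ there, and then $x,P$ are local coordinates. The curve $P^2+xQ=0$ is singular at this point if and only if $Q$ vanishes there. In this case, write $\lambda x+\mu P$ for the linear part of $Q$. The tangent cone of $\Delta$ is $P^2+\mu xP+\lambda x^2$, so both branches are transverse to $x=0$, and $\mu^2\neq4\lambda$ by (b). Along the fiber $v=0$, the right-hand side of \eqref{e:X0} has differential
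\begin{equation*}
(t^2-\lambda w^2)\,dx+w(2t-\mu w)\,dP.
\end{equation*}
Since $\mu^2\neq4\lambda$, this is nonzero for $(t,w)\neq(0,0)$.
\end{proof}

Let $X=X(P,Q)$ be the blow-up of the $\nu$ double points of $X_0$. It is smooth and projective. Being fibered in conics over a rational surface, it is rationally connected.

\subsection{The cohomology of $X$}

\begin{theorem}\label{t:cohomology}
If $(P,Q)$ is admissible, then $H^*(X,\bZ)$ is torsion-free, $b_1(X)=b_5(X)=0$, and
\begin{equation*}
b_3(X)=2p_a(\widetilde\Delta)-2.
\end{equation*}
\end{theorem}

\begin{proof}
As $X$ is rationally connected, it is simply connected and $H^2(X,\cO_X)=0$. Hence $b_1=b_5=0$, and $b_2=b_4$ is the Picard number.

By (d), the preimage in $X_0$ of every irreducible plane curve is a prime divisor of multiplicity one. The generic fiber has Picard group $\bZ$, so the divisor class group of $X_0$ has rank $2$. Therefore $b_2(X)=2+\nu$. Let $V$ be the set of vertices. The smooth locus of $\widetilde\Delta$ has Euler characteristic $2-2p_a(\widetilde\Delta)$, so Lemma \ref{l:singular} gives
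\begin{equation*}
\chi(X_0)=2\chi(\bP^2)+\chi(\Delta\smallsetminus V)=8-2p_a(\widetilde\Delta)-\nu.
\end{equation*}
Each blow-up replaces a point by a smooth quadric surface, so $\chi(X)=\chi(X_0)+3\nu$. Thus $b_3=2+2b_2-\chi(X)=2p_a(\widetilde\Delta)-2$.

By simple connectedness and Poincar\'e duality, it remains to show that the torsion subgroup of $H^3(X,\bZ)$, which is $\Br(X)$, vanishes. The Brauer group of a field surjects onto that of any smooth conic over it. Hence every class in $\Br(X)$ is the pullback of some $\gamma\in\Br(\bC(\bP^2))$. For each irreducible curve $D\subset\bP^2$, the residue $\partial_D\gamma\in H^1(\bC(D),\bQ/\bZ)$ must vanish in the function field of $\pi^{-1}(D)$. If $D\not\subset\Delta$, then $\bC(D)$ is algebraically closed in that field, and so $\partial_D\gamma=0$. If $D\subset\Delta$, its algebraic closure there is $\bC(D)(\sqrt{x/z})$, and so $\partial_D\gamma$ is either zero or the class of $x/z$.

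We now use the exact sequence \cite[Theorem 1]{AM72}
\begin{equation*}
0\to\Br(\bC(\bP^2))\to\bigoplus_DH^1(\bC(D),\bQ/\bZ)\to\bigoplus_{p\in\bP^2(\bC)}\bQ/\bZ,
\end{equation*}
whose last map adds the ramification along all branches through $p$. At a vertex, $x/z$ has order $\pm1$ on each of the two branches. So $\gamma$ has nonzero residue along both branches or along neither. By (c), it has nonzero residue along every component of $\Delta$ or along none. Thus $\gamma\in\{0,\alpha\}$, and its pullback to $X$ is zero.
\end{proof}

\begin{corollary}\label{c:diagonal}
Suppose that $(P,Q)$ is admissible and $p_a(\widetilde\Delta)=1$. Then $H^*(X,\bZ)$ is torsion-free, vanishes in odd degrees, and is generated by algebraic cycles. The diagonal $\Gamma_X$ satisfies
\begin{equation}\label{e:kunneth}
[\Gamma_X]=\sum_i[A_i\times B_i]\qquad\text{in $H^6(X\times X,\bZ)$}
\end{equation}
for some algebraic cycles $A_i,B_i$ on $X$. In particular, $X$ has an integral cohomological decomposition of the diagonal.
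\end{corollary}

\begin{proof}
All classes of degree $2$ and $4$ are Hodge classes. They are algebraic by the Lefschetz theorem and by Voisin's theorem that the integral Hodge conjecture holds for uniruled threefolds \cite{Voi06}. By the K\"unneth formula, \eqref{e:kunneth} holds whenever the $A_i$ and the $B_i$ represent dual bases of $H^*(X,\bZ)$.
\end{proof}

\section{The case of polygons}\label{s:polygons}

We now exhibit pairs with $p_a(\widetilde\Delta)=1$.

\subsection{Polygons inscribed in two lines}

Let $c=(c_j)_{j\in\bZ/2n}$ be a tuple of scalars. Set $v_j=(0:c_j:1)$ for $j$ even and $v_j=(1:c_j:0)$ for $j$ odd. The line joining $v_{j-1}$ to $v_j$ is defined by
\begin{equation}\label{e:lines}
\ell_j=\begin{cases}y-c_{j-1}x-c_jz&\text{if $j$ is even,}\\ y-c_jx-c_{j-1}z&\text{if $j$ is odd.}\end{cases}
\end{equation}
We say that lines are \emph{in general position} if they are distinct and no three are concurrent.

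Over any infinite field, up to $2n-1$ consecutive lines \eqref{e:lines} can be put in general position. Indeed, choose the $c_j$ one at a time, so that each new line avoids the earlier intersection points and each new $v_j$ avoids the earlier lines; this excludes finitely many values at each step. Any three of the $\ell_j$ belong to such a consecutive sequence. Hence all $2n$ lines are in general position for $c$ in a nonempty Zariski open subset of $\bA^{2n}_\bQ$.

Set
\begin{equation*}
\Phi_c=\prod_j\ell_j,\qquad P_c=\prod_{j\text{ even}}(y-c_jz)+\prod_{j\text{ odd}}(y-c_jx)-y^n.
\end{equation*}
The forms $\Phi_c$ and $P_c^2$ agree modulo $x$ and modulo $z$, so $\Phi_c=P_c^2+xzQ_c$ for a unique $Q_c$.

\begin{lemma}\label{l:polygon}
If the $\ell_j$ are in general position, then $(P_c,Q_c)$ is admissible and $p_a(\widetilde\Delta)=1$.
\end{lemma}

\begin{proof}
The zeros of $P_c$ on $\Lambda$ are the $2n$ distinct points $v_j$, and these are the vertices. So $\widetilde\Delta$ is a cycle of $2n$ lines. On each of them $x/z$ is a coordinate.
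\end{proof}

We write $X_c=X(P_c,Q_c)$. By \eqref{e:affine}, this is a model of \eqref{e:intro} with $a_i=c_{2i-1}$ and $b_i=c_{2i}$.

\subsection{Smoothing the vertices}

Fix a polygon in general position. Let $\Sigma$ be the scheme of tuples $(Q,p_1,\dots,p_\nu)$, where $Q$ is a form of degree $2n-2$ and the $p_i\in\bP^2\smallsetminus\Lambda$ are singular points of $P_c^2+xzQ=0$. The form $Q_c$ and the crossings of the polygon give a point $o\in\Sigma$. Both $\Sigma$ and $o$ are defined over $\bQ(c)$.

\begin{proposition}\label{p:smoothing}
The scheme $\Sigma$ is smooth at $o$. On a dense Zariski open subset of the component through $o$, the curve $P_c^2+xzQ=0$ is irreducible of geometric genus one, and its only singularities are ordinary nodes at $p_1,\dots,p_\nu$.
\end{proposition}

\begin{proof}
The product of all but two of the $\ell_j$ is nonzero at exactly one of the $\binom{2n}2$ nodes of the polygon. The forms of degree $2n-2$ make up a space of dimension $\binom{2n}2$, so evaluation at the nodes is an isomorphism on this space. The Hessian of $\Phi_c$ at each crossing is invertible. It follows that the $3\nu$ equations of $\Sigma$ have independent differentials at $o$, and that the tangent space is identified with the forms vanishing at all crossings. Thus $\Sigma$ is smooth at $o$, and the values $\tau_j=Q(v_j)$ are local coordinates centered there.

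Take a point close to $o$ in the classical topology with all $\tau_j\neq0$. Its curve can be singular only near the nodes of the polygon, and near each crossing it has exactly one ordinary node. Near $v_j$, in the coordinates of Lemma \ref{l:singular}, its equation is
\begin{equation*}
\tau_jx+P^2+\mu xP+\lambda x^2+(\text{terms of order at least $3$}),
\end{equation*}
with $\mu^2-4\lambda$ bounded away from zero. This function has a unique critical point near the origin, with critical value $\tau_j^2/(\mu^2-4\lambda)+O(\tau_j^3)\neq0$. So every vertex is smoothed. The normalization of the curve is then a smoothing of a cycle of lines, and is connected of genus one. The asserted properties are constructible and hold on a nonempty classical open subset of the component, so they hold on a dense Zariski open subset.
\end{proof}

\section{Tensor forms in characteristic two}\label{s:forms}

In this section we work over $k=\overline{\mathbb F}_2$, and all differentials are taken over $k$.

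\subsection{Wildly ramified conics}

\begin{definition}\label{d:wild}
Let $B\subset\bP^2_k$ be a reduced curve with simple normal crossings. A pair $g,h\in k(\bP^2)^\times$ is \emph{wild along $B$} if, for every component $D$ of $B$,
\begin{enumerate}[label=(\alph*)]
\item $h$ has a simple pole along $D$;
\item $g$ is a unit at the generic point of $D$, and $g|_D$ is not a square in $k(D)$.
\end{enumerate}
\end{definition}

Fix such a pair and a nonempty open subset $U\subset\bP^2_k\smallsetminus B$ on which $h$ is regular and $g$ is invertible. The equation
\begin{equation}\label{e:conic2}
t_0^2+t_0t_1+ht_1^2=gt_2^2
\end{equation}
defines a smooth family of conics $C\to U$. Let $L=k(C)$.

\begin{lemma}\label{l:local}
Let $A$ be the local ring of $\bP^1_L$ at a closed point, with fraction field $M$. Let $\phi\colon\Spec A\to\bP^2_k$ be a $k$-morphism whose restriction to $\Spec M$ lifts to $C$. At the image $p$ of the closed point, let $f$ be a local equation of $B$ and let $\eta$ be a local generator of $\Omega^2_{\bP^2}$. Then
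\begin{equation*}
\phi^*(\eta^{\otimes2}/f)\in(\Omega^2_A)^{\otimes2}.
\end{equation*}
\end{lemma}

\begin{proof}
The module $\Omega^1_A$ is free of finite rank. Let $\varpi$ be a uniformizer of $A$. We omit $\phi^*$ from the notation and set $e=\ord(f)$. It suffices to prove that
\begin{equation}\label{e:goal}
\eta\in\varpi^{\lceil e/2\rceil}\Omega^2_A.
\end{equation}
There is nothing to show if $e=0$.

Suppose that $e\geq2$. Since $B$ has simple normal crossings, $\eta/f$ is a unit times either $d\log f\wedge du$ with $u$ regular, or $d\log f_1\wedge d\log f_2$ with $f=f_1f_2$. For any $a\in M^\times$, we have $d\log a\in\ord(a)\,d\varpi/\varpi+\Omega^1_A$. So $\eta/f$ has at most a simple pole, that is, $\eta\in\varpi^{e-1}\Omega^2_A$. This implies \eqref{e:goal}.

Suppose that $e=1$, and take $\varpi=f$. If $p$ is a closed point, it is a smooth point of $B$, and we may take $\eta=df\wedge du$ for local coordinates $f,u$ vanishing at $p$. Then $u=\varpi b$ with $b\in A$, and $\eta=\varpi\,d\varpi\wedge db$.

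The remaining case is that $e=1$ and $p$ is the generic point of a component $D$. Here we use the conic. We have $\ord(h)=-1$ and $g\in A^\times$. Let $(t_0,t_1,t_2)$ be a nonzero solution of \eqref{e:conic2} in $M$, so that $(t_0,t_1)\neq(0,0)$. When nonzero, $t_0^2$ has even order and $ht_1^2$ has odd order. The order of $t_0t_1$ is strictly larger than the minimum of these two orders. Hence exactly one of $t_0^2$ and $ht_1^2$ is the leading term of the left-hand side. The right-hand side has even order, so the leading term is $t_0^2$. Therefore
\begin{equation*}
g=a^2+\varpi b,\qquad\text{where $a=t_0/t_2\in A^\times$ and $b\in A$.}
\end{equation*}
As $g|_D$ is not a square, its differential is nonzero, and we may take $\eta=df\wedge dg$. In characteristic two we obtain $\eta=\varpi\,d\varpi\wedge db$, which proves \eqref{e:goal}.
\end{proof}

\subsection{An invariant of $R$-equivalence}

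\begin{proposition}\label{p:invariant}
Assume that $\deg B\geq7$. Let $Y$ be any projective $k$-scheme with a morphism $\pi\colon Y\to\bP^2_k$ such that $\pi^{-1}(U)\cong C$ over $U$. Then in $Y(L)$, the generic point of $C$ is not $R$-equivalent to any point of $C(k)$.
\end{proposition}

\begin{proof}
Let $F$ be the equation of $B$ and let $d$ be its degree. Choose a nonzero form $G$ of some degree $N\geq1$ which vanishes on $\bP^2\smallsetminus U$, and a generator $\omega$ of the trivial line bundle $\Omega^2_{\bP^2}(3)$. Then
\begin{equation*}
\sigma=G^{\,d-6}\,(\omega^{\otimes2}/F)^{\otimes N}
\end{equation*}
is a nonzero rational section of $(\Omega^2_{\bP^2})^{\otimes2N}$ which is regular on $U$. Since $d>6$, it is locally $(\eta^{\otimes2}/f)^{\otimes N}$ times a regular function vanishing outside $U$. For $q\in Y(L)$, define
\begin{equation*}
\inv(q)=\begin{cases}(\pi\circ q)^*\sigma&\text{if $\pi(q)\in U$,}\\0&\text{otherwise,}\end{cases}
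\qquad\inv(q)\in(\Omega^2_L)^{\otimes2N}.
\end{equation*}

We claim that $\inv$ is constant on $R$-equivalence classes. Let $\psi\colon\bP^1_L\to Y$ be a morphism and set $\phi=\pi\circ\psi$. If $\phi$ maps the generic point outside $U$, then it maps every point outside $U$, and $\inv\circ\psi=0$. Otherwise, Lemma \ref{l:local} shows that $\phi^*\sigma$ is a global section of $(\Omega^2_{\bP^1_L})^{\otimes2N}$ which vanishes at every point mapped outside $U$. Thus
\begin{equation*}
\inv(\psi(a))=a^*\phi^*\sigma\qquad\text{for all $a\in\bP^1(L)$.}
\end{equation*}
The sheaf of differentials of $\bP^1_L$ over $k$ is $(\Omega^1_L\otimes_L\cO_{\bP^1})\oplus\cO_{\bP^1}(-2)$. Hence $(\Omega^2_{\bP^1_L})^{\otimes2N}$ is the direct sum of $(\Omega^2_L)^{\otimes2N}\otimes_L\cO_{\bP^1}$ and of line bundles of negative degree. So $\phi^*\sigma$ is pulled back from $\Spec L$, and $a^*\phi^*\sigma$ does not depend on $a$. This proves the claim.

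Since $C\to U$ is smooth, pullback of differentials is injective, and the generic point of $C$ has nonzero invariant. A point of $C(k)$ factors through $\Spec k$, and so its invariant is zero.
\end{proof}

\section{The threefolds are not stably rational}\label{s:main}

\subsection{The main theorem}

\begin{theorem}\label{t:main}
Let $n\geq7$.
\begin{enumerate}[label=(\alph*)]
\item If the entries of $c\in\bC^{2n}$ are algebraically independent over $\bQ$, then $X_c$ is not universally $R$-trivial.
\item The same holds for some polygon in general position with $c\in\overline\bQ{}^{2n}$.
\item There is an admissible pair $(P,Q)$ such that $\widetilde\Delta$ is a smooth curve of genus one and $X(P,Q)$ is not universally $R$-trivial.
\end{enumerate}
Each of these smooth projective rationally connected threefolds satisfies $H^3(X,\bZ)=0$ and the other conclusions of Corollary \ref{c:diagonal}. None of them is $\bA^1$-connected, retract rational or stably rational.
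\end{theorem}

We first transfer Proposition \ref{p:invariant} to characteristic zero, and then show that it applies to polygons.

\subsection{Lifting to characteristic zero}Let $\xi$ be the generic point of the special fiber of $\bP^2_\cO$. Its local ring $\cO_\xi$ is a discrete valuation ring with fraction field $K(\bP^2)$ and residue field $k(\bP^2)$.

\begin{proposition}\label{p:criterion}
Let $g,h\in\cO_\xi^\times$, and suppose that $(\bar g,\bar h)$ is wild along a simple normal crossings curve of degree at least $7$. Then no smooth projective model over $\Kbar$ of the threefold
\begin{equation}\label{e:lift}
r^2-gs^2=1+4h
\end{equation}
is universally $R$-trivial.
\end{proposition}

\begin{proof}
Choose an open neighborhood $\cU\subset\bP^2_\cO$ of $\xi$ on which $h$ is regular and $g$ is invertible. The equation
\begin{equation*}
t_0^2+t_0t_1-ht_1^2=gt_2^2
\end{equation*}
defines a smooth family of conics $\cC\subset\cU\times_\cO\bP^2_\cO$. Setting $r=1+2t_0/t_1$ and $s=2t_2/t_1$ shows that $\cC_K$ is birational to \eqref{e:lift}. The special fiber $C$ of $\cC$ is the family \eqref{e:conic2} attached to $(\bar g,\bar h)$. Let $\cY$ be the closure of $\cC$ in $\bP^2_\cO\times_\cO\bP^2_\cO$. Its special fiber $Y$ satisfies the hypotheses of Proposition \ref{p:invariant}, with $U=\cU_k$. By Hensel's lemma, there is a point $q\in\cC(\cO)$.

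Suppose that the assertion is false. By (R1), a projective resolution $X\to\cY_{\Kbar}$ is universally $R$-trivial. Lift $q$ to $X(\Kbar)$ and join it to the generic point of $X$ by a chain of rational curves over $\Kbar(X)$. The image of this chain in $\cY$ is defined over $K'(\cC)$ for some finite extension $K'/K$. Its ring of integers $\cO'$ still has residue field $k$. Therefore the local ring of $\cC_{\cO'}$ at the generic point of $C$ is a discrete valuation ring with fraction field $K'(\cC)$ and residue field $L=k(C)$. Applying (R2) over this ring, we find that the generic point of $C$ is $R$-equivalent in $Y(L)$ to the reduction of $q$. This contradicts Proposition \ref{p:invariant}.
\end{proof}

\subsection{Folding a polygon}

Choose $c_0,\dots,c_n\in\cO$ such that the reduced lines $\bar\ell_1,\dots,\bar\ell_n$ are in general position, and choose units $\epsilon_1,\dots,\epsilon_{n-1}\in\cO^\times$. Put $\epsilon_0=\epsilon_n=0$, and complete $c$ to an element of $\cO^{2n}$ by setting
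\begin{equation}\label{e:fold}
c_{-j}=c_j+4\epsilon_j\qquad\text{for $0\leq j\leq n$.}
\end{equation}
Write $F=\ell_1\cdots\ell_n$.

\begin{lemma}\label{l:fold}
We have $\Phi_c=F^2(1+4h)$ for some $h\in\cO_\xi^\times$ such that $(x/z,\bar h)$ is wild along $B=\{\bar F=0\}$.
\end{lemma}

\begin{proof}
The remaining sides of the polygon are the $\ell_{1-j}$ for $1\leq j\leq n$. By \eqref{e:lines} and \eqref{e:fold}, we have $\ell_{1-j}=\ell_j-4m_j$, where $m_j=\epsilon_{j-1}x+\epsilon_jz$ for $j$ even and $m_j=\epsilon_jx+\epsilon_{j-1}z$ for $j$ odd. Hence
\begin{equation*}
\frac{\Phi_c}{F^2}=\prod_{j=1}^n\Big(1-4\frac{m_j}{\ell_j}\Big)=1+4h,\qquad\text{with }\bar h=\sum_{j=1}^n\frac{\bar m_j}{\bar\ell_j}.
\end{equation*}
The form $\bar m_j$ is nonzero and does not involve $y$, so it is not proportional to $\bar\ell_j$. Thus $\bar h$ has a simple pole along each line of $B$. On each of these lines $x/z$ is a coordinate, and so it is not a square.
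\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $c$ be as in \eqref{e:fold}. By Lemma \ref{l:fold} and Proposition \ref{p:criterion}, the smooth projective models over $\Kbar$ of $r^2-xs^2=\Phi_c(x,y,1)$ are not universally $R$-trivial. Note that only the residue classes of the $2n$ parameters $c_0,\dots,c_n,\epsilon_1,\dots,\epsilon_{n-1}$ have been constrained.

For (a): each residue class is uncountable, so we may choose the parameters, and hence the entries of $c$, to be algebraically independent over $\bQ$. The fields $\Kbar$ and $\bC$ are algebraically closed of characteristic zero and have the same cardinality. So there is an isomorphism $\Kbar\cong\bC$ carrying $c$ to any given algebraically independent tuple.

For (b) and (c), we fix any isomorphism $\Kbar\cong\bC$. Each residue class contains infinitely many algebraic numbers. We may therefore choose algebraic parameters for which the $2n$ lines are in general position. This proves (b).

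For (c): take the polygon from (b) and consider the $K$-scheme $\Sigma$ of Proposition \ref{p:smoothing}. Since $o$ is a smooth $K$-point, every $2$-adic neighborhood of $o$ in $\Sigma(K)$ is Zariski dense in the component through $o$. Hence there is a form $Q\in Q_c+8\,\cO[x,y,z]$ such that $\Phi=P_c^2+xzQ$ defines a geometrically irreducible nodal curve of genus one with no singular point on $\Lambda$. We have
\begin{equation*}
\Phi=F^2(1+4h'),\qquad\text{where }h'=h+\frac{xz(Q-Q_c)}{4F^2}\equiv h\pmod{2\cO_\xi}.
\end{equation*}
So Proposition \ref{p:criterion} applies to $r^2-xs^2=\Phi(x,y,1)$. It remains to verify Definition \ref{d:admissible}(d). The class $\alpha$ is unramified along $\Lambda$, because $\Phi$ restricts to a nonzero square on both lines. If $x/z$ were a square on $\Delta$, then $\alpha$ would have no residues and would be zero. The threefold would then be rational, which we have just excluded.

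The last two assertions follow from Lemma \ref{l:polygon}, Corollary \ref{c:diagonal} and (R1).
\end{proof}

\section{Conjectures}\label{s:conjectures}

\subsection{The diagonal in the Chow group}

Let $X$ be as in Corollary \ref{c:diagonal}, and let the cycles $A_i,B_i$ represent dual bases of its cohomology. Then
\begin{equation*}
\varepsilon=\Gamma_X-\sum_iA_i\times B_i\in\CH^3(X\times X)
\end{equation*}
is an idempotent correspondence whose cohomology class is zero.

\begin{conjecture}\label{c:chow}
We have $\varepsilon=0$. In particular, $X$ is universally $\CH_0$-trivial.
\end{conjecture}

A counterexample would be a nonzero integral Chow motive $(X,\varepsilon)$ over $\bC$ with no cohomology. If the conjecture holds, then Theorem \ref{t:main} also provides three-dimensional examples for \cite[Questions 1.1 and 1.2]{FL26}, which concern the decomposition of the diagonal in the Chow group.

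\end{document}
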